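\documentclass[10pt,twoside,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Xr}{X_0^{\mathrm{reg}}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\vol}{\operatorname{vol}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Balanced metrics on smoothings of normal complex spaces]{Balanced metrics on smoothings\\ of normal complex spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

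\begin{abstract}
We study the existence of balanced metrics on smoothings of singular compact complex spaces. We prove that every small smoothing of a normal space in the Fujiki class $\mathcal C$ is balanced, in any dimension and with no further assumption on the singularities or on the canonical bundle. For conifold transitions of K\"ahler Calabi-Yau threefolds this is a theorem of Fu, Li and Yau. More generally, it suffices that a resolution of the singular space is balanced and has no non-zero holomorphic $2$-form with exact real part. Both conditions are inherited by the smoothing, so that geometric transitions can be iterated. We also show that a compact complex manifold which is meromorphically dominated by a balanced one is balanced.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact complex manifold of complex dimension $n\geq 2$. A Hermitian metric on $M$, with fundamental form $\omega$, is said to be \emph{balanced} when $d\omega^{n-1}=0$. Such metrics were first studied systematically by Michelsohn \cite{Mic}, who showed that the only obstruction to their existence is a non-zero positive current which is the $(1,1)$-part of an exact one. The existence of a balanced metric is necessary for solving the Hull-Strominger system \cite{Hull,Str}, and it is the starting point for the geometric flows attached to that system.

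In the presence of a transitive Lie group, existence becomes an algebraic problem. For almost abelian Lie algebras it was solved by Fino and Paradiso \cite{FP}, who used the answer to study the balanced and anomaly flows and to verify, in that setting, the conjecture of \cite{FV} on balanced and SKT metrics (see \cite{Kwo} for general homogeneous spaces). Without symmetry, two basic sources of balanced manifolds are modifications and smoothings. The first is well understood: by the work of Alessandrini and Bassanelli \cite{AB1,AB2}, being balanced is a bimeromorphic invariant. In particular, every manifold in the Fujiki class $\mathcal C$, that is, bimeromorphic to a K\"ahler manifold, is balanced.

Much less is known about smoothings, although they are the way in which non-K\"ahler Calabi-Yau manifolds arise from algebraic ones \cite{Fri}, and Reid \cite{Rei} proposed to use them to connect the moduli spaces of Calabi-Yau threefolds. The fundamental result is due to Fu, Li and Yau \cite{FLY}: if one contracts disjoint $(-1,-1)$-curves in a K\"ahler Calabi-Yau threefold and smooths the resulting nodes, one obtains a balanced manifold. Their proof is a gluing construction, based on the explicit Ricci-flat metrics on the conifold and on its smoothing.

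Some hypothesis is needed even when there are no singularities, since the Iwasawa manifold has arbitrarily small deformations which are not balanced \cite{AB0}. For families of smooth manifolds, stability has been proven under several forms of the $\partial\db$-lemma \cite{Wu,FY,AU,RWZ}.

In this paper we treat arbitrary normal singularities, in every dimension. We prove that \emph{every small smoothing of a compact normal space in the class $\mathcal C$ is balanced}. This is a special case of a stability theorem. Call a compact complex manifold \emph{stably balanced} if it is balanced and no non-zero holomorphic $2$-form on it has exact real part. This includes the class $\mathcal C$, balanced $\partial\db$-manifolds and balanced manifolds with $h^{2,0}=0$. Theorem \ref{main} states that, \emph{if the central fibre of a proper flat family is normal and has a stably balanced resolution, then all nearby smooth fibres are stably balanced}. Hence any finite sequence of contractions and small smoothings starting from a K\"ahler manifold produces a balanced manifold. Neither normality nor the condition on $2$-forms can be dropped. Unlike \cite{FLY}, our proof gives existence only, and does not describe the metrics near the vanishing cycles.

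Our second result (Theorem \ref{images}) is that \emph{the image of a balanced manifold under a dominant meromorphic map is balanced}. For holomorphic submersions this was proven in \cite{Mic}, and for modifications in \cite{AB2}.

We work with Michelsohn's obstruction, but we keep the whole exact current $\Omega$ and not only its $(1,1)$-part. If the smooth fibres carry such currents, a rescaled limit exists on the regular part of the central fibre, and the difficulty is to extend it to a resolution without losing positivity. For this we use that $\Omega\wedge\Omega$ is exact and non-negative on complex surfaces, a fact which underlies the energy of harmonic currents of Forn\ae ss and Sibony \cite{FS}. Applied on the smooth fibres, it bounds the $(2,0)$-part of the limit near the singularities. The sign of the residues along the exceptional divisor is then read off on complete intersection surfaces, which deform with the family. Pull-backs of positive $\partial\db$-closed $(1,1)$-currents were studied earlier in \cite{AB1,AB2} for modifications and in \cite{DS} for maps between K\"ahler manifolds.

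The article is organized in the following way. Section \ref{sec_currents} introduces semi-taming currents and stably balanced manifolds. In Section \ref{sec_images} we discuss extension across analytic subsets and prove the theorem on meromorphic images. The limit current is constructed in Section \ref{sec_limits} and extended to a resolution in Section \ref{sec_res}. Section \ref{sec_smooth} contains the stability theorem, its consequences and some examples.

\section{Semi-taming currents}\label{sec_currents}

Compact manifolds are assumed to be connected. We write $\langle S,\varphi\rangle=\int S\wedge\varphi$ for the pairing of a current with a test form, and we normalize $d^c$ so that $dd^c\log|z|^2=\delta_0$ on $\C$. By de Rham's theorem, a current on a possibly non-compact manifold is exact if and only if it vanishes on all closed test forms.

A real $2$-current on a complex manifold decomposes as
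\[
\Omega=T+\sigma+\overline\sigma,
\]
with $T$ real of bidegree $(1,1)$ and $\sigma$ of bidegree $(2,0)$. We use this notation throughout, also with indices. If $\Omega$ is closed, then
\begin{equation}\label{closed}
\db\sigma=-\partial T,\qquad dd^cT=0.
\end{equation}

\begin{definition}
A closed real $2$-current $\Omega$ is \emph{semi-taming} if $T\geq0$. A compact complex manifold is \emph{stably balanced} if its only exact semi-taming current is zero.
\end{definition}

This agrees with the terminology of the introduction.

\begin{proposition}\label{char}
A compact complex manifold is stably balanced if and only if it is balanced and every holomorphic $2$-form with exact real part vanishes. In particular, K\"ahler manifolds, balanced $\partial\db$-manifolds and balanced manifolds with $h^{2,0}=0$ are stably balanced.
\end{proposition}
\begin{proof}
By \cite{Mic}, the manifold is balanced if and only if $T=0$ for every exact semi-taming current. When $T=0$, the form $\sigma$ is holomorphic by \eqref{closed}. This proves the first claim. Such a $\sigma$ is $d$-closed and $\partial$-exact, so on a $\partial\db$-manifold it is $\partial\db$-exact, hence zero by bidegree.
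\end{proof}

\begin{lemma}\label{L1}
Locally, a semi-taming current is the differential of a real $1$-form with $L^1$ coefficients.
\end{lemma}
\begin{proof}
The coefficients of $T$ are measures, so they lie in $W^{-1/2,p}_{\rm loc}$ for $p>1$ close to $1$. The operator $\db$ has injective symbol on $(2,0)$-forms, so $\sigma\in W^{-1/2,p}_{\rm loc}$ by \eqref{closed}. In a chart, let $G$ be the Euclidean Green operator and $\chi$ a cut-off function. Then $\beta=d^*G(\chi\Omega)$ lies in $W^{1/2,p}_{\rm loc}\subset L^1_{\rm loc}$. On a ball where $\chi=1$, the form $\Omega-d\beta=d^*G(d\chi\wedge\Omega)$ is smooth and closed, so it has a smooth primitive.
\end{proof}

We shall compare currents on different fibres of a holomorphic submersion $\pi\colon\mathcal N\to\Delta$, where $\Delta$ is a polydisc and the fibres $N_t$ have dimension $n$. Let $t_k\to0$. In a product chart for $\pi$, currents on $N_{t_k}$ become currents on a fixed open subset of $\C^n$. We say that a sequence of currents on $N_{t_k}$ is \emph{bounded}, or \emph{converges}, on an open subset of $N_0$ if this holds weakly in such charts. By the Banach-Steinhaus theorem, this does not depend on the charts, and one may use test forms depending smoothly on $t$. Bounded sequences have convergent subsequences. The case of a fixed manifold is included, by taking $t_k=0$.

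\begin{lemma}\label{propagation}
Let $C\subset N_0$ be a compact connected Riemann surface with non-empty smooth boundary. Assume that $C$ lies in a fibre of a holomorphic map $q$ to $\C^{n-1}$, defined near $C$ in $\mathcal N$, such that $q|_{N_0}$ is a submersion along $C$. Let $F_k$ be distributions on $N_{t_k}$. If $\db F_k$ is bounded near $C$ and $F_k$ is bounded near $\partial C$, then $F_k$ is bounded near $C$.
\end{lemma}
\begin{proof}
Since $(q,\pi)$ is a submersion along $C$, the surface $C$ belongs to a smooth family of bordered Riemann surfaces $C_p$ contained in the fibres of this map. Let $\varphi$ be a test form of degree $2n$ on $\mathcal N$, supported close to an interior point of $C$. On each $N_t$ write $\varphi=a\wedge q^*\!\vol$, where $\vol$ is the Euclidean volume form. Solve $i\partial\db v=a$ on each $C_p$, with $v=0$ on $\partial C_p$. The solution is smooth in $p$ and vanishes on the surfaces which miss the support of $\varphi$.

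Let $\chi$ vanish near the boundaries $\partial C_p$ and equal $1$ outside thin collars of them. On $N_t$ we have
\[
\varphi=\db\left(-i\chi\,\partial v\wedge q^*\!\vol\right)+i\,\db\chi\wedge\partial v\wedge q^*\!\vol .
\]
The form in brackets is supported near $C$ and the last summand near $\partial C$. Hence $\langle F_k,\varphi\rangle$ is bounded.
\end{proof}

\section{Meromorphic images}\label{sec_images}

Let $E$ be a nowhere dense analytic subset of a complex manifold $M$ of dimension $n$. A semi-taming current may have a component along $E$, so it is not determined by its restriction to $M\setminus E$. This component is recorded by the periods of a primitive, which motivates the following notion.

\begin{definition}
Let $\alpha$ be a real $1$-current on $M\setminus E$. An \emph{extension} of $\alpha$ over an open set $V\subset M$ is a real $1$-form $\hat\alpha\in L^1_{\rm loc}(V)$ such that $\hat\alpha-\alpha$ is exact on $V\setminus E$. It is \emph{positive} if $d\hat\alpha$ is semi-taming on $V$.
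\end{definition}

\begin{lemma}\label{gluing}
Two extensions of $\alpha$ over the same open set have the same differential. If $\alpha$ has an extension, or a positive extension, near every point of $M$, then it has one over $M$.
\end{lemma}
\begin{proof}
Let $\alpha_j$ be extensions over open sets $V_j$, with $\alpha_j=\alpha+dh_j$ on $V_j\setminus E$. Away from $E$, the differential of $h_j-h_l$ is $\alpha_j-\alpha_l$, which is locally integrable on $V_j\cap V_l$. The set $E$ has zero $(2n-1)$-dimensional Hausdorff measure, so it is removable for functions with integrable gradient. Thus $h_j-h_l\in W^{1,1}_{\rm loc}(V_j\cap V_l)$, and $d(h_j-h_l)=\alpha_j-\alpha_l$ holds across $E$. This proves the first claim.

If the $V_j$ cover $M$ and $\{\rho_l\}$ is a subordinate partition of unity, the forms $\alpha_j+d\big(\sum_l\rho_l(h_l-h_j)\big)$ agree on overlaps. They define an extension over $M$, whose differential on $V_j$ is $d\alpha_j$.
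\end{proof}

\begin{lemma}\label{limit}
Assume that $\alpha_k\to\alpha$ as currents on $M\setminus E$ and that each $\alpha_k$ has a positive extension $\hat\alpha_k$ over $M$. Then $\alpha$ has a positive extension $\hat\alpha$ over $M$, and $d\hat\alpha_k\to d\hat\alpha$.
\end{lemma}
\begin{proof}
Put $\Omega_k=d\hat\alpha_k$. Fix $x\in M$ and choose coordinates centred at $x$ such that no coordinate axis is contained in $E$ near $x$. Given $j$, denote by $z'$ the coordinates other than $z_j$. A small circle in the $j$-th axis misses $E$. Hence there are non-negative cut-off functions $\chi(z_j)$ and $\chi'(z')$, equal to $1$ near the origin, such that the positive form $\Lambda=\chi\chi'\vol_{z'}$ is closed near $E$. Then
\[
\langle T_k,\Lambda\rangle=\langle\hat\alpha_k,d\Lambda\rangle=\langle\alpha_k,d\Lambda\rangle
\]
is bounded. Summing over $j$, we see that $T_k$ has bounded mass near $x$. By \eqref{closed} and Lemma \ref{propagation}, applied to a small disc in a coordinate axis, $\sigma_k$ is bounded near $x$ as well.

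Let $\hat\Omega$ be the limit of a subsequence of $\Omega_k$ near $x$. It is semi-taming, so by Lemma \ref{L1} it has a primitive $\alpha_B\in L^1(B)$ on a small ball $B$. A closed test form $\lambda$ of degree $2n-1$ on $B\setminus E$ can be written as $d\Lambda$, with $\Lambda$ a test form on $B$. Therefore
\[
\langle\alpha_B,\lambda\rangle=\langle\hat\Omega,\Lambda\rangle=\lim\,\langle\hat\alpha_k,\lambda\rangle=\lim\,\langle\alpha_k,\lambda\rangle=\langle\alpha,\lambda\rangle,
\]
and $\alpha_B$ is a positive extension of $\alpha$ over $B$. Lemma \ref{gluing} gives a positive extension $\hat\alpha$ over $M$. It also shows that every subsequential limit of $\Omega_k$ equals $d\hat\alpha$.
\end{proof}

\begin{theorem}\label{images}
Let $f\colon M\dashrightarrow N$ be a dominant meromorphic map between compact complex manifolds. If $M$ is balanced, then $N$ is balanced. If $M$ is stably balanced, then $N$ is stably balanced.
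\end{theorem}
\begin{proof}
A smooth modification of a balanced manifold is balanced \cite{AB2}. A non-zero holomorphic $2$-form with exact real part pushes forward under a modification to a form of the same kind. After resolving the indeterminacies, we may therefore assume that $f$ is holomorphic and surjective.

Let $\Omega=d\alpha$ be semi-taming on $N$, and let $E$ be the critical set of $f$, so that $f^*\alpha$ is defined on $M\setminus E$. On a small coordinate ball $B\subset N$, regularize $\alpha$ by convolution. This gives smooth forms $\alpha_k\to\alpha$ with $T_k=(d\alpha_k)^{1,1}\geq0$. Each $f^*\alpha_k$ is its own positive extension over $f^{-1}(B)$, and $f^*\alpha_k\to f^*\alpha$ away from $E$. By Lemmas \ref{limit} and \ref{gluing}, $f^*\alpha$ has a positive extension $\hat\alpha$ over $M$, and $f^*T_k\to(d\hat\alpha)^{1,1}$ on $f^{-1}(B)$. This limit is zero, because $M$ is balanced.

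Let $m=\dim M$ and $n=\dim N$, and choose Hermitian metrics with $\omega_M\geq f^*\omega_N$. By Lelong's inequality, the integrals of $\omega_M^{m-n}$ over the regular fibres of $f$ are bounded below by some $c>0$. For a test function $\chi\geq0$ on $B$, Fubini's theorem gives
\[
c\int_N\chi\,T_k\wedge\omega_N^{n-1}\leq\int_M f^*(\chi T_k)\wedge\omega_M^{m-1}\longrightarrow0 .
\]
Hence $T=0$, and $N$ is balanced. Now $\sigma$ is holomorphic and $f^*\sigma$ has exact real part. If $M$ is stably balanced, then $f^*\sigma=0$, so that $\sigma=0$.
\end{proof}

In particular, being stably balanced is a bimeromorphic invariant. We call an irreducible reduced compact complex space \emph{stably balanced} if one, and hence every, resolution of it is. By Proposition \ref{char}, this holds for all irreducible spaces in the class $\mathcal C$.

\section{Limits of semi-taming currents}\label{sec_limits}

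In this section and the next, $\pi\colon\X\to\Delta$ is a proper flat holomorphic map onto a polydisc, and $X_0=\pi^{-1}(0)$ is a connected normal space of dimension $n\geq2$. The nearby fibres are then connected. The singular set $Z$ of $X_0$ has dimension at most $n-2$, and we put $\Xr=X_0\setminus Z$. By flatness, $\pi$ is a submersion of manifolds on the open set $\X^\circ$ of points at which the fibre is smooth. We fix a sequence $t_k\to0$ such that the fibres $X_{t_k}$ are smooth.

Near a point $z\in Z$ we use the following \emph{local model}. A neighbourhood of $z$ in $\X$ is embedded over $\Delta$ as a closed subspace of $B\times\Delta'$, where $B\subset\C^N$ is a ball with coordinates $y$ centred at $z$. Functions and forms on $B$ can thus be restricted to all nearby fibres. The sheaf of holomorphic vector fields on $\X$ tangent to the fibres is coherent, and we choose generators $\xi_1,\dots,\xi_m$ on this neighbourhood. They span the tangent space of the fibre at each of its points lying in $\X^\circ$.

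\begin{proposition}\label{compactness}
Let $\Omega_k$ be non-zero exact semi-taming currents on $X_{t_k}$. After multiplying by positive constants and passing to a subsequence, they converge on $\Xr$ to a non-zero exact semi-taming current.
\end{proposition}
\begin{proof}
Fix a Hermitian metric on $\X$, and let $m_k$ be the total mass of $T_k$. We first show that this mass cannot concentrate on $Z$. In a local model, $T_k$ is a positive $dd^c$-closed current of bidimension $(n-1,n-1)$ on $B$. For such a current, the mass in a ball of radius $r$, divided by $r^{2n-2}$, is non-decreasing in $r$ \cite{Sko}. So the mass of $T_k$ in a small ball centred on $Z$ is at most $Cr^{2n-2}m_k$. Since $Z$ has zero $(2n-2)$-dimensional Hausdorff measure, it is covered by finitely many such balls with $C\sum r_i^{2n-2}\leq\frac12$. Hence at least half of the mass of $T_k$ lies in a fixed compact subset of $\X^\circ$, for $k$ large.

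Next, we construct a compact set $K\subset\Xr$ with the following property: if $m_k$ is bounded and $\sigma_k$ is bounded near $K$, then $\sigma_k$ is bounded on $\Xr$. In a local model at $z\in Z$, choose a linear map $q_0\colon\C^N\to\C^{n-2}$ and $r>0$ such that $Z\cap q_0^{-1}(0)\cap\{|y|\leq r\}=\{0\}$. For small $\delta>0$, the compact set
\[
\Sigma_z=\{y\in X_0:\ r/2\leq|y|\leq r,\ |q_0(y)|\leq\delta\}
\]
misses $Z$. Put $W_z=\{y\in X_0:|y|<r/2,\ |q_0(y)|<\delta/2\}$, and let $x\in W_z\setminus Z$.

Take a generic linear map $q\colon\C^N\to\C^{n-1}$ whose first $n-2$ components are close to $q_0$. By Sard's theorem, its fibre $L$ through $x$ misses $Z$ and is transverse to $\Xr$. For a generic $r'\in(r/2,r)$, the component of $L\cap X_0\cap\{|y|\leq r'\}$ through $x$ is a compact Riemann surface with non-empty boundary, and this boundary lies in $\Sigma_z$. If $m_k$ is bounded, then $\db\big(\sigma_k(\xi_i,\xi_j)\big)$ is bounded away from $Z$, by \eqref{closed}. Lemma \ref{propagation} shows that $\sigma_k$ is bounded near $x$ as soon as it is bounded near $\Sigma_z$. Cover $Z$ by finitely many sets $W_z$. The union of $X_0\setminus\bigcup W_z$ and of the corresponding sets $\Sigma_z$ is the required $K$.

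Choose finitely many product charts, with cut-off functions $\eta_i$ such that the interiors of the sets $\{\eta_i=1\}$ cover $K$, and put
\[
s_k=\sum_i\|\eta_i\sigma_k\|_{H^{-n-1}} .
\]
This is finite by \eqref{closed} and elliptic regularity, since measures lie in $H^{-n-1}_{\rm loc}$. If $m_k=0$, then $\sigma_k$ is holomorphic and non-zero, so $s_k>0$. We may therefore rescale so that $m_k+s_k=1$. Then $\Omega_k$ is bounded on $\Xr$. After passing to a subsequence, $m_k$ converges and $\Omega_k$ converges to a semi-taming current $\Omega$.

If $\lim m_k>0$, then $T\neq0$ by the first paragraph. Suppose that $m_k\to0$ and $\Omega=0$. For a slightly larger cut-off function $\eta_i'$ and any $l$, the interior elliptic estimate gives
\[
\|\eta_i\sigma_k\|_{H^{-n-1}}\leq C_l\left(m_k+\|\eta_i'\sigma_k\|_{H^{-l}}\right).
\]
A sequence of distributions with fixed compact support which tends weakly to zero tends to zero in some $H^{-l}$. Thus $s_k\to0$, a contradiction. So $\Omega\neq0$.

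Finally, $\pi$ is differentiably trivial near any compact subset of $\Xr$. Hence a closed test form on $\Xr$ is a smooth limit of closed forms on $X_{t_k}$, on which $\Omega_k$ vanishes. It follows that $\Omega$ is exact.
\end{proof}

\section{Extension to a resolution}\label{sec_res}

Let $\nu\colon\hat X\to X_0$ be a resolution which is a composition of blow-ups and an isomorphism over $\Xr$, and for which $E=\nu^{-1}(Z)$ is a simple normal crossing divisor \cite{BM}. We identify $\hat X\setminus E$ with $\Xr$. Throughout this section, $\Omega_k$ are exact semi-taming currents on $X_{t_k}$ which converge on $\Xr$ to $\Omega=d\alpha$. We shall prove that $\alpha$ has a positive extension over $\hat X$. The first step is a reduction to smooth forms.

\begin{lemma}\label{regularization}
Every point of $Z$ has a neighbourhood $U$ in $\X$ with the following property. For small $\varepsilon>0$, there are smooth exact semi-taming forms $\Omega_k^\varepsilon$ on $U\cap X_{t_k}$ and a smooth $1$-form $\alpha^\varepsilon$ on $U\cap\Xr$ such that, on $U\cap\Xr$,
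\[
\Omega_k^\varepsilon\to d\alpha^\varepsilon\ \text{ in }C^\infty_{\rm loc}\text{ as }k\to\infty,\qquad
\alpha^\varepsilon\to\alpha\ \text{ weakly as }\varepsilon\to0 .
\]
\end{lemma}
\begin{proof}
In a local model, put $\Phi_a=\exp(a_1\xi_1)\circ\dots\circ\exp(a_m\xi_m)$. For $a\in\C^m$ small, these maps are defined on a fixed neighbourhood $U$, and they preserve the fibres and $\X^\circ$.

The module generated by the $\xi_j$ is closed under brackets. Therefore the flow of $\xi_i$ maps $(\xi_1,\dots,\xi_m)$ to linear combinations of these fields, with a coefficient matrix which solves a linear differential equation and equals the identity at time zero. Consequently, the vectors $\partial\Phi_a(x)/\partial a_j$ are obtained from the vectors $\xi_l(\Phi_a(x))$ by a matrix which is uniformly close to the identity. So there is $\varepsilon_0>0$ such that $a\mapsto\Phi_a(x)$ is a submersion from $\{|a|<\varepsilon_0\}$ to the fibre through $x$, for all $x\in U\cap\X^\circ$.

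For $\varepsilon<\varepsilon_0$, let $\rho_\varepsilon$ be a smooth probability density with compact support in $\{|a|<\varepsilon\}$. The operator
\[
S\longmapsto S^\varepsilon=\int\Phi_a^*S\;\rho_\varepsilon(a)\,da
\]
acts on currents on the smooth parts of the fibres. It commutes with $d$, preserves bidegree and positivity, and tends to the identity as $\varepsilon\to0$. By the submersion property, it is given by a smooth kernel depending smoothly on $t$. For $x$ in a compact subset of $U\cap\X^\circ$, this kernel is supported in a compact subset of $\X^\circ$. Thus the operator turns weak convergence into $C^\infty_{\rm loc}$ convergence, and the claim follows.
\end{proof}

In the next three lemmas we fix $U$ and $\varepsilon$, and we omit $\varepsilon$ from the notation. So $\Omega_k=d\alpha_k$ and $\Omega=d\alpha$ are smooth. Consider
\begin{equation}\label{P}
P_k=(\Omega_k\wedge\Omega_k)^{2,2}=T_k\wedge T_k+2\,\sigma_k\wedge\overline{\sigma}_k .
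\end{equation}
Both summands are non-negative on complex $2$-planes. Moreover $dd^cP_k=0$, since $P_k$ is the $(2,2)$-part of a closed form.

We shall use the following observation twice. Let $Y_k\subset X_{t_k}$ be analytic subsets and $\lambda$ a closed test form on the ball $B$ of a local model. Assume that, near the support of $\lambda$, the $Y_k$ are submanifolds converging smoothly to a submanifold $Y\subset\Xr$ which meets this support in a compact set. Then
\begin{equation}\label{boundary}
\sup_k\left|\int_{Y_k}\alpha_k\wedge\Omega_k\wedge\lambda\right|<\infty .
\end{equation}
Indeed, by Stokes' theorem the integral is unchanged if $\alpha_k$ is replaced by any other primitive of $\Omega_k|_{Y_k}$ near the support of $\lambda$. On a compact manifold with boundary, a smoothly convergent sequence of exact forms has smoothly convergent primitives, and \eqref{boundary} follows.

\begin{lemma}\label{sigma}
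The form $\sigma$ is locally integrable on $\nu^{-1}(U\cap X_0)$.
\end{lemma}
\begin{proof}
Let $\hat x\in E$ and work in a local model at $z=\nu(\hat x)$. Choose generic linear coordinates, so that $0$ is isolated in $Z\cap\{y_I=0\}$ for every set $I$ of $n-2$ indices. There are non-negative cut-off functions $\chi'(y_I)$ and $\chi''(y_{I^c})$, equal to $1$ near the origin, such that the closed form $\lambda=\chi'\,d\chi''\wedge\vol_{y_I}$ vanishes near $Z$. By Stokes' theorem and \eqref{boundary}, the integrals
\[
\int_{X_{t_k}}\chi'\chi''\,P_k\wedge\vol_{y_I}=\int_{X_{t_k}}\alpha_k\wedge\Omega_k\wedge\lambda
\]
are bounded. Put $\beta=dd^c|y|^2$. Summing over $I$, we see that $P_k\wedge\beta^{n-2}$ has uniformly bounded mass in a fixed neighbourhood of $z$.

We now use a Chern-Levine-Nirenberg argument. Let $u$ be smooth and plurisubharmonic, with $1\leq u\leq C_0$, and let $\chi$ be a cut-off function. Completing the square gives
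\[
dd^c(\chi^2u^2)\geq2\chi^2u\,dd^cu-8u^2\,d\chi\wedge d^c\chi+u^2\,dd^c\chi^2 .
\]
For a positive $dd^c$-closed $(n-1,n-1)$-form $Q$ on $X_{t_k}$, defined near the support of $\chi$, it follows that
\[
\int\chi^2\,dd^cu\wedge Q\leq C\int_{\operatorname{supp}\chi}\beta\wedge Q,
\]
with $C$ depending only on $\chi$ and $C_0$. Apply this successively to $Q=P_k\wedge(dd^cu)^j\wedge\beta^{n-3-j}$, for $j=0,\dots,n-3$. On a smaller neighbourhood $W$ of $z$ we get
\begin{equation}\label{CLN}
\int_{W\cap X_{t_k}}\sigma_k\wedge\overline\sigma_k\wedge(dd^cu)^{n-2}\leq C,
\end{equation}
where $C$ is independent of $k$ and depends on $u$ only through $C_0$.

Since $\nu$ is a composition of blow-ups, there are coordinates centred at $\hat x$ of the form $x_j=g_j/g_0$. Here $g_0,\dots,g_n$ are holomorphic near $z$ in $\C^N$, and $g_0\not\equiv0$ on $X_0$. Fix $\gamma>0$, take $u=1+(|g|^2+\delta)^\gamma$ in \eqref{CLN}, and let $k\to\infty$ and then $\delta\to0$. Near $\hat x$, where $g_0\neq0$, we have
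\[
dd^c|g|^{2\gamma}\geq\gamma\,|g_0|^{2\gamma}\,dd^c\log(1+|x|^2).
\]
By Fatou's lemma, $|g_0|^{2\gamma(n-2)}|\sigma|^2$ is integrable near $\hat x$, with respect to a smooth metric on $\hat X$. For $\gamma$ small, $|g_0|^{-2\gamma(n-2)}$ is integrable too, and the Cauchy-Schwarz inequality concludes the proof.
\end{proof}

Let $c$ be a germ of holomorphic map from $(\C,0)$ to $U\cap X_0$, with $c^{-1}(Z)=\{0\}$. Since $c^*d\alpha=c^*T\geq0$ away from the origin, the limit
\[
\operatorname{res}(c)=\lim_{r\to0}\int_{|\zeta|=r}c^*\alpha
\]
is monotone and exists in $[-\infty,\infty)$. The disc $c$ need not deform to the smooth fibres, so the sign of this residue is not evident.

\begin{lemma}\label{residue}
For every such germ, $\operatorname{res}(c)\geq0$.
\end{lemma}
\begin{proof}
\emph{Step 1: a surface containing the disc.} Work in a local model at $z=c(0)$, and let $\Gamma$ be the irreducible curve germ parametrized by $c$. Let $h=(h_1,\dots,h_{n-2})$ be generic linear combinations of generators of the ideal of $\Gamma$ in $\C^N$, and put $S_t=X_t\cap\{h=0\}$.

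Away from $\Gamma$ the generators have no common zero. By Sard's theorem, $h|_{\Xr}$ is a submersion along $S_0\setminus(\Gamma\cup Z)$, and $S_0\cap Z$ has dimension zero. At a smooth point of $\Gamma\setminus\{z\}$, the differentials of the generators span the conormal space of $\Gamma$ in $\Xr$, which has dimension $n-1$. Hence the analytic subset of $\Gamma$ where the matrix $(\xi_jh_i)$ has rank less than $n-2$ is proper.

After shrinking, $S_0\cap Z=\{z\}$ and $(h,\pi)$ is a submersion along $S_0\setminus\{z\}$. So $S_0$ is a surface containing $\Gamma$, smooth away from $z$, and $S_{t_k}\to S_0$ smoothly away from $z$. By semicontinuity of the fibre dimension, $S_{t_k}$ has pure dimension two.

Let $\chi\geq0$ be a cut-off function with small support, equal to $1$ near $z$. By \eqref{P}, Stokes' theorem on $S_{t_k}$ and \eqref{boundary},
\[
2\int_{S_{t_k}}\chi\,\sigma_k\wedge\overline\sigma_k\leq\int_{S_{t_k}}\chi\,\Omega_k\wedge\Omega_k=\int_{S_{t_k}}\alpha_k\wedge\Omega_k\wedge d\chi\leq C .
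\]
Thus the restriction of $\sigma$ to $S_0\setminus\{z\}$ is square integrable near $z$. On a surface, this condition does not depend on the choice of a metric. In the rest of the proof all forms are restricted to $S_0\setminus\{z\}$.

\emph{Step 2: closed extension to a resolution of $S_0$.} Let $\hat S\to S_0$ be a resolution given by the blow-up of an ideal $(f_1,\dots,f_p)$ with zero set $\{z\}$, such that the exceptional curve $e=\bigcup e_i$ has simple normal crossings \cite{BM,HR}. Put $\ell=\log|f|^2+|y|^2$. The form $dd^c\ell$ extends from $\hat S\setminus e$ to a K\"ahler form $\kappa$ on $\hat S\subset S_0\times\mathbb P^{p-1}$.

Let $\mu$ be a smooth convex function on $\R$, with $\mu=0$ on $(-\infty,-3]$, $\mu''>0$ on $[-2,-1]$ and $\mu'=1$ on $[-\frac12,\infty)$. The function $j\mu(\ell/j)$ vanishes near $e$. For $j$ large, Stokes' theorem gives
\[
\int\chi\,T\wedge\left(\mu'(\ell/j)\,\kappa+\tfrac1j\,\mu''(\ell/j)\,d\ell\wedge d^c\ell\right)
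=\int\chi\,\Omega\wedge dd^c\big(j\mu(\ell/j)\big)=-\int d\chi\wedge\Omega\wedge d^c\ell ,
\]
and the right-hand side is independent of $j$. In particular, $T$ is integrable near $e$.

Put $\chi_j=\vartheta(\ell/j)$, where $\vartheta$ is smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. The identity above, and the same identity with $\kappa$ in place of $\Omega$, give
\[
\int(T+\kappa)\wedge d\chi_j\wedge d^c\chi_j=O(1/j).
\]
For a test $1$-form $\psi$ on $\hat S$, the Cauchy-Schwarz inequality yields
\[
\left|\int\Omega\wedge d\chi_j\wedge\psi\right|\leq C\left(\int\chi\,T\wedge\kappa\right)^{\frac12}\left(\int T\wedge d\chi_j\wedge d^c\chi_j\right)^{\frac12}+C\,\|\chi\sigma\|_{L^2}\|d\chi_j\|_{L^2},
\]
which tends to zero. Hence the locally integrable form $\Omega$ defines a closed current $\tilde\Omega$ on $\hat S$. It is semi-taming.

\emph{Step 3: the sign of the periods.} On a small polydisc around a point of $e$, let $\beta$ be an $L^1$ primitive of $\tilde\Omega$, and let $s_i$ be local equations of the components of $e$. Away from $e$, the form $\alpha-\beta$ is closed, so it is cohomologous to $\sum r_i\,d^c\log|s_i|^2$ for unique real numbers $r_i$. These do not depend on $\beta$, so each $r_i$ is constant along $e_i$. The form $\beta+\sum r_i\,d^c\log|s_i|^2$ is a local extension of $\alpha$. By Lemma \ref{gluing}, $\alpha$ has an extension $\hat\alpha$ over $\hat S$, with
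\[
d\hat\alpha=\tilde\Omega+[R],\qquad R=\sum r_ie_i .
\]

Fix $i$. Let $\ell_i$ be the logarithm of the squared norm of the canonical section of $\mathcal O(e_i)$, for a metric with curvature form $\theta_i$. For $j$ large, the smooth closed $(1,1)$-form
\[
\tau_j=\theta_i+dd^c\mu(\ell_i+j)=\big(1-\mu'(\ell_i+j)\big)\theta_i+\mu''(\ell_i+j)\,d\ell_i\wedge d^c\ell_i
\]
has compact support, which shrinks to $e_i$ as $j\to\infty$. Moreover $\tau_j\geq-C\kappa$, with $C$ independent of $j$. Since $\langle d\hat\alpha,\tau_j\rangle=0$, we obtain
\[
R\cdot e_i=-\int T\wedge\tau_j\leq C\int_{\operatorname{supp}\tau_j}T\wedge\kappa\longrightarrow0 .
\]
Write $R=R_+-R_-$, with $R_\pm$ effective and without common components. Then $R\cdot R_-\leq0$, so $R_-^2\geq R_+\cdot R_-\geq0$. The intersection form on the components of $e$ is negative definite \cite{Mum}. Hence $R_-=0$, and $\hat\alpha$ is a positive extension.

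Finally, lift $c$ to $\hat S$, and take $r$ so small that the image of $\{|\zeta|\leq r\}$ lies in a chart. The regularizations of $\hat\alpha$ by convolution have semi-taming differential, so their integrals over the boundary circle are non-negative. Near this circle $\hat\alpha-\alpha$ is exact and $\alpha$ is smooth. Thus these integrals converge to $\int_{|\zeta|=r}c^*\alpha$, which proves the claim.
\end{proof}

The next proof uses the following properties of locally flat currents \cite[4.1.15--4.1.20]{Fed}. Locally integrable forms, and bounded functions times integration currents over submanifolds, are locally flat, and so are their differentials. If a locally flat current is supported in a submanifold, its value on a test form depends only on the pull-back of the form to that submanifold. If it has dimension $p$ and its support has zero $p$-dimensional Hausdorff measure, it vanishes.

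\begin{lemma}\label{smoothext}
The form $\alpha$ has a positive extension over $\nu^{-1}(U\cap X_0)$.
\end{lemma}
\begin{proof}
By Lemma \ref{gluing}, we may work near a point of $E$, in coordinates in which $E=\{x_1\cdots x_l=0\}$. Let $v\in\C^n$ have no zero component. A small disc $D\subset\C v$ centred at the origin meets $E$ only there. For every sufficiently close translate $D'$, Stokes' theorem gives
\[
\int_{D'\setminus E}T+\sum_{p\in D'\cap E}r(p)=\int_{\partial D'}\alpha\leq C,
\]
where $r(p)$ is the residue of $\zeta\mapsto\nu(p+\zeta v)$. By Lemma \ref{residue}, all terms on the left are non-negative. Using $n$ independent vectors $v$ and Fubini's theorem, we find that $T$ is integrable near the origin. Together with Lemma \ref{sigma}, this shows that $\Omega$ defines a current $\tilde\Omega$ with $L^1$ coefficients.

Now fix $v$. The function $r$ is non-negative and bounded on the smooth part of $E$. It is measurable, being locally a decreasing limit of continuous functions. Put
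\[
\hat\Omega=\tilde\Omega+r\,[E].
\]
Near a smooth point of $E$, choose affine coordinates $(s,w)$ such that $E=\{s=0\}$ and the lines $w=\mathrm{const}$ are parallel to $v$. Let $\chi(s)$ be a cut-off function equal to $1$ near $0$. Stokes' theorem on each of these lines gives
\begin{equation}\label{fibrewise}
\langle\hat\Omega,\chi\,\eta\rangle=\int\alpha\wedge d\chi\wedge\eta
\end{equation}
for every test form $\eta$ of top degree in the variables $w$. If $\psi$ is a test form of degree $2n-3$ in these variables, it follows that
\[
\langle\hat\Omega,d(\chi\psi)\rangle=\int d\alpha\wedge d\chi\wedge\psi+\int\alpha\wedge d\chi\wedge d\psi=\int d(\alpha\wedge d\chi\wedge\psi)=0 .
\]
The current $d\hat\Omega$ is locally flat and supported in $E$, so it vanishes near the smooth points of $E$. It has dimension $2n-3$, while the singular set of $E$ has real dimension at most $2n-4$. Therefore $d\hat\Omega=0$, and $\hat\Omega$ is semi-taming.

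Let $\hat\alpha$ be an $L^1$ primitive of $\hat\Omega$ on a small polydisc $V$. Then $\hat\alpha-\alpha$ is closed on $V\setminus E$, and by \eqref{fibrewise} it vanishes on the closed test forms $d\chi\wedge\eta$. For $\int\eta=1$, these forms are Poincar\'e dual to the meridians of the components of $E$, which generate $H_1(V\setminus E,\R)$. Hence $\hat\alpha-\alpha$ is exact on $V\setminus E$.
\end{proof}

We now return to the original, unregularized currents.

\begin{proposition}\label{extension}
If exact semi-taming currents on $X_{t_k}$ converge on $\Xr$ to $\Omega=d\alpha$, then $\Omega$ is the restriction of an exact semi-taming current on $\hat X$.
\end{proposition}
\begin{proof}
Let $U$ be as in Lemma \ref{regularization}. By Lemma \ref{smoothext}, each $\alpha^\varepsilon$ has a positive extension over $\nu^{-1}(U\cap X_0)$. By Lemma \ref{limit}, so does $\alpha$. Near the points of $\hat X\setminus E$, a positive extension is provided by Lemma \ref{L1}. Lemma \ref{gluing} then gives a positive extension $\hat\alpha$ over $\hat X$, and $d\hat\alpha$ is the required current.
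\end{proof}

\section{Balanced metrics on smoothings}\label{sec_smooth}

\begin{theorem}\label{main}
Let $\pi\colon\X\to\Delta$ be a proper flat holomorphic map onto a polydisc, whose central fibre $X_0$ is a connected normal complex space of dimension $n\geq2$. If $X_0$ has a stably balanced resolution, then every smooth fibre $X_t$ with $t$ sufficiently close to $0$ is stably balanced. In particular, it admits a balanced metric.
\end{theorem}
\begin{proof}
Otherwise there are $t_k\to0$ such that $X_{t_k}$ is smooth and carries a non-zero exact semi-taming current. By Proposition \ref{compactness}, we may assume that these currents converge on $\Xr$ to a non-zero exact current. By Proposition \ref{extension}, the limit extends to a non-zero exact semi-taming current on $\hat X$. This is impossible, since $\hat X$ is stably balanced by Theorem \ref{images}.
\end{proof}

We refer to the smooth fibres close to $X_0$, in a given family as above, as \emph{small smoothings} of $X_0$.

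\begin{corollary}\label{fujiki}
Every small smoothing of a connected normal compact complex space in the Fujiki class $\mathcal C$ is balanced. This applies in particular to normal Moishezon spaces.
\end{corollary}

Say that $M'$ is obtained from a compact complex manifold $M$ by a \emph{geometric transition} if there is a bimeromorphic map from $M$ to a normal compact space of which $M'$ is a small smoothing.

\begin{corollary}\label{transitions}
Geometric transitions preserve the class of stably balanced manifolds. In particular, every manifold obtained by finitely many geometric transitions from a K\"ahler manifold, from a balanced $\partial\db$-manifold, or from a balanced manifold with $h^{2,0}=0$, is balanced.
\end{corollary}

Both corollaries follow from Theorems \ref{main} and \ref{images} and Proposition \ref{char}. The existence statement of \cite{FLY} is the case of a single transition, in which $M$ is a K\"ahler Calabi-Yau threefold and the singularities are nodes.

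\begin{remark}
The condition on holomorphic $2$-forms cannot be removed from Theorem \ref{main}. The Iwasawa manifold is balanced and carries a non-zero exact holomorphic $2$-form. By \cite{AB0}, it has arbitrarily small deformations which are not balanced.
\end{remark}

\begin{remark}
Normality cannot be removed either. For $0<|t|<1$, the Hopf manifold $(\C^n\setminus\{0\})/t^{\Z}$ is the bundle over $\mathbb P^{n-1}$ with fibre $\C^*/t^{\Z}$ associated with the tautological $\C^*$-bundle. It is not balanced, since it contains a divisor and has $b_2=0$. The curves $\C^*/t^{\Z}$ degenerate $\C^*$-equivariantly to a nodal rational curve. The Hopf manifolds therefore smooth an irreducible non-normal space, whose normalization is the blow-up of $\mathbb P^n$ at a point. By Corollary \ref{fujiki}, no family of Hopf manifolds, or of any other non-balanced manifolds, has a normal flat limit in the class $\mathcal C$.
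\end{remark}

\begin{example}
The theorem also applies outside the class $\mathcal C$, for instance to quotients of almost abelian solvmanifolds. Let $A\in\mathfrak{gl}(n-1,\C)$ satisfy $\operatorname{Re}\operatorname{tr}A=0$, and let $G=\C\times\C^{n-1}$, with the product
\[
(z,w)\cdot(z',w')=\big(z+z',\,w+e^{(\operatorname{Re}z)A}w'\big).
\]
The standard complex structure is left-invariant, and it admits a left-invariant balanced metric by \cite[Theorem 3.1]{FP}. Suppose that $e^{aA}$ preserves a lattice $L\subset\C^{n-1}$, for some $a>0$. For $b>0$, let $M$ be the quotient of $G$ by $(a\Z+ib\Z)\ltimes L$. We claim that $M$ is stably balanced if no eigenvalue of $A$ has real part in $\frac{2\pi}{b}\Z$.

Let $\sigma$ be a holomorphic $2$-form on $M$ with exact real part. The coefficients of its lift to $G$ are $L$-periodic, so they depend only on $z$. On each torus $z=\mathrm{const}$, it restricts to a constant $(2,0)$-form with exact real part, hence to zero. Thus $\sigma=dz\wedge f(z)\,dw$, where the holomorphic row vector $f$ satisfies
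\[
f(z+ib)=f(z),\qquad f(z+a)\,e^{aA}=f(z).
\]
Expanding $f=\sum_kf_k\,e^{2\pi kz/b}$, we get $f_k\,e^{aA}=e^{-2\pi ka/b}f_k$. The assumption on $A$ forces $f=0$, which proves the claim.

By Theorems \ref{images} and \ref{main}, for every finite group $F$ of biholomorphisms of $M$, all resolutions and all small smoothings of $M/F$ are balanced. The choice $A=\operatorname{diag}(1,-1)$ gives the Lie algebra $\mathfrak b_6$ of \cite{FP}, and the assumption becomes $b\notin2\pi\Z$.
\end{example}

\end{document}
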